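\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcL}{\mathcal{L}}

\title{Unit-distance avoiding sets are exponentially sparse\\ in every unconditional norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Moser's problem asks for the largest density of a measurable subset of $\R^n$ with no two points at distance $1$. For the Euclidean norm this density decays exponentially in $n$, by a theorem of Frankl and Wilson. The known proofs use rotations, permutations of the coordinates, or special polytopes.

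We prove exponential decay for every norm that is invariant under changes of sign of the coordinates, at a rate that does not depend on the norm. This is the correct order of magnitude. The result follows from a statement in which no norm appears: if a set has density greater than $e^{-cn}$, then its differences, taken coordinatewise in absolute value, fill a long box. The proof combines an induction in the style of Frankl and R\"odl with a one-dimensional inequality for reflections.
\end{abstract}

\section{Introduction}

A subset of $\R^n$ is \textit{$1$-avoiding} if no two of its points are at distance exactly $1$. Moser asked how dense such a set can be (see~\cite{Cro67}). The question makes sense for any norm, and it is the density counterpart of the Hadwiger--Nelson colouring problem.

\begin{defn}
The \textit{upper density} of a measurable set $A\subset\R^n$ is
\[
\overline\delta(A)=\limsup_{N\to\infty}\frac{|A\cap[-N,N]^n|}{(2N)^n}.
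\]
For a normed space $X=(\R^n,\|\cdot\|)$, let $m_1(X)$ be the supremum of $\overline\delta(A)$ over measurable sets $A$ that are $1$-avoiding in $X$. Let $\chi_m(X)$ be the least number of such sets that cover $X$. Note that $\chi_m(X)\ge 1/m_1(X)$.
\end{defn}

The Euclidean case has been studied the most. In the plane, Croft~\cite{Cro67} constructed a set of density $0.22936$, and Ambrus, Csisz\'arik, Matolcsi, Varga and Zs\'amboki~\cite{ACMVZ24} proved Erd\H{o}s's conjecture that $m_1<1/4$. In high dimensions the basic result is the following.

\begin{thm}[\cite{FW81}]
The maximum density of a $1$-avoiding set in Euclidean $n$-space is at most $(1.207+o(1))^{-n}$.
\end{thm}

Davies~\cite{Dav26a} recently improved the base to $2$. In the other direction there are constructions of density $(3\sqrt3/2+o(1))^{-n}$, see~\cite{Hof26,Dav26b}.

Much less is known for other norms. We always have $m_1(X)\ge4^{-n}$: take open balls of radius $1/2$ around a maximal set of points at mutual distances at least $2$. If the unit ball tiles space by translations then $m_1(X)\ge2^{-n}$, and Bachoc and Robins conjectured that equality holds (see~\cite{BBMP19}).

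The number $2^{-n}$ comes from clustering. A set has \textit{block structure} if it is a union of blocks, with distances less than $1$ inside each block and greater than $1$ between blocks. Keleti, Matolcsi, de Oliveira Filho and Ruzsa~\cite{KMOR16} showed that such a set has density at most $2^{-n}$, by an argument that works in any norm. Cohen and Mani~\cite{CM24} proved that dense and typical planar $1$-avoiding sets show a statistical form of clustering, and asked whether an extremal set can be taken to have block structure. They also pointed out that the compactness principle behind their work~\cite{Bou86,Buk08} needs curvature and fails for $\ell_\infty$.

Without block structure, it is not even known whether $m_1(X)$ is exponentially small for every norm. The existing proofs of exponential decay each use a special feature of the norm.
\begin{itemize}
\item The linear programming bounds of~\cite{OV10,BPT15,Dav26a} use rotation invariance and the decay of Bessel functions.
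\item If the norm is invariant under permutations and sign changes of the coordinates, then the distance between two $0/1$ vectors depends only on their Hamming distance. The Frankl--Wilson graph is then available.
\item For the cube and for the Voronoi cells of the lattices $A_n$ and $D_n$ there are special lattice graphs~\cite{BBMP19}.
\end{itemize}
Finite unit-distance graphs cannot settle the general case. Indeed, Alon, Buci\'c and Davies~\cite{ABD26} showed that a typical norm on $\R^n$ has ordinary chromatic number at most $2n$.

In this work we prove exponential decay for all unconditional norms. A norm on $\R^n$ is \textit{unconditional} if $\|(\pm x_1,\dots,\pm x_n)\|=\|(x_1,\dots,x_n)\|$ for every choice of signs.

\begin{thm}\label{t:main}
There is an absolute constant $c>0$ such that every unconditional normed space $X=(\R^n,\|\cdot\|)$ satisfies
\[
m_1(X)\le e^{-cn}\qquad\text{and hence}\qquad \chi_m(X)\ge e^{cn}.
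\]
\end{thm}

Thus $m_1(X)=e^{-\Theta(n)}$ uniformly over this class. The class consists of all finite-dimensional Banach lattices. The part of the unit ball in the positive orthant may be any convex down-set. It may mix flat and curved pieces at any scales, and no two coordinates need play the same role. Examples are modular norms with a different Orlicz function in each coordinate, and iterated $\ell_p$-sums with varying exponents. We are not aware of an earlier exponential bound in this generality.

The theorem also has a coordinate-free form.

\begin{cor}\label{c:rank}
If the group of linear isometries of $X$ contains a subgroup isomorphic to $(\Z/2\Z)^r$, then $m_1(X)\le e^{-cr}$.
\end{cor}

We deduce Theorem~\ref{t:main} from a structural result about dense sets. For $A,B\subset\R^n$, define the \textit{absolute difference set}
\[
\Delta(A,B)=\bigl\{(|x_1-y_1|,\dots,|x_n-y_n|)\,:\,x\in A,\ y\in B\bigr\}.
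\]

\begin{thm}\label{t:box}
For every $R\ge1$ there is $c(R)>0$ such that the following holds for all $n$. Suppose $A\subset\R^n$ is measurable with $\overline\delta(A)>e^{-c(R)n}$, and let $\tau_1,\dots,\tau_n>0$. Then $\Delta(A,A)$ contains a box $[l_1,u_1]\times\dots\times[l_n,u_n]$ with
\[
l_j\le\tau_j\quad\text{for all }j,\qquad\text{and}\qquad \sum_{j=1}^n\frac{u_j}{\tau_j}>Rn.
\]
\end{thm}

Some sides of the box may be single points. Every point of the box is realized exactly, with no exceptional set. This is what makes the theorem useful for a forbidden set as thin as a sphere. For a suitable choice of the $\tau_j$, the lowest corner of the box lies in the unit ball and the highest corner lies outside it, so the box meets the unit sphere.

To prove Theorem~\ref{t:box} we eliminate the coordinates one at a time. The scheme is modelled on the Frankl--R\"odl proof of the forbidden intersection theorem~\cite{FR87}, in which each step either increases the density or widens the range of forbidden values. In our setting, the slices of a set at heights $s+t$ and $s-t$ are interchangeable when seen from height $s$, so we may take their union. This increases the density unless the fibres are nearly invariant under reflection in each other's points. In that case Kneser's inequality forces the fibres to be nearly full on long intervals, and the pigeonhole principle then realizes a whole interval of distances.

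Our results fall short of the full picture in two ways. We do not treat arbitrary norms. Also, our constant is tiny: the proof gives $c>2^{-10^9}$, so it improves no bound for the Euclidean norm and does not approach $2^{-n}$.

\subsection*{Outline}

In \S\ref{s:prelim} we fix notation, reduce to periodic sets, and record the consequence of Kneser's inequality that we need. In \S\ref{s:norms} we prove Theorem~\ref{t:main} and Corollary~\ref{c:rank} using Theorem~\ref{t:box}. In \S\ref{s:line} we prove the one-dimensional inequality, which is the heart of the paper. In \S\ref{s:boxes} we apply it to each coordinate in turn and prove Theorem~\ref{t:box}. We close in \S\ref{s:more} with some observations and questions.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

We write $|E|$ for the Lebesgue measure of $E$. Subsets of $\R$ are denoted $a,b$ and are identified with their indicator functions. A set or function on $\R^n$ is \textit{periodic} if it is invariant under $P\Z^n$ for some positive integer $P$. We write $\fint$ for the average over a period, and $\delta(A)=\fint\ind_A$ for the density of a periodic set. Periodic sets that appear together always have the same period.

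We use the two tent functions
\[
w_0(t)=(1-|t|)_+,\qquad w(t)=\tfrac1{144}(12-|t|)_+ .
\]
Both have integral $1$. For periodic Borel sets $A,B\subset\R^n$ we define the weighted density of pairs
\[
Q_n(A,B)=\fint\!\int_{\R^n}\ind_A(x)\ind_B(x+z)\prod_{j=1}^nw(z_j)\,dz\,dx .
\]
The function $w$ is the autocorrelation of $\frac1{12}\ind_{[0,12]}$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{e:lower}
Q_n(A,A)=\fint\left(\frac{|A\cap(x+[0,12]^n)|}{12^n}\right)^2dx\ \ge\ \delta(A)^2 .
\end{equation}

\subsection{Approximation}

The next lemma lets us rescale, restrict to a subspace, and pass to a periodic set.

\begin{lemma}\label{l:approx}
Let $A\subset\R^n$ be measurable with $\overline\delta(A)>\delta$. Let $T:\R^r\to\R^n$ be linear and injective, and let $\Lambda>0$. There is a periodic Borel set $B\subset\R^r$ with $\delta(B)>\delta$ such that $T(x-y)\in A-A$ whenever $x,y\in B$ and $\|x-y\|_\infty\le\Lambda$.
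\end{lemma}
\begin{proof}
After removing a null set we may assume that $A$ is Borel. Fix $\delta'$ with $\delta<\delta'<\overline\delta(A)$. Choose an integer $K$ so large that $\delta'K^r>\delta P^r$, where $P=K+\lceil\Lambda\rceil+1$. For $z\in\R^n$ put
\[
B_z=\{v\in[0,K]^r: z+Tv\in A\}.
\]
As $N\to\infty$, the average of $|B_z|/K^r$ over $z\in[-N,N]^n$ differs by $o(1)$ from the density of $A$ in $[-N,N]^n$. So $|B_z|>\delta'K^r$ for some $z$. Take $B=B_z+P\Z^r$. Two points of $B$ at $\ell_\infty$-distance at most $\Lambda$ lie in the same translate of $B_z$.
\end{proof}

If $E$ is a subspace of $X$, take $T$ to be an isomorphism onto $E$ and take $\Lambda$ large. The lemma then gives
\begin{equation}\label{e:sub}
m_1(X)\le m_1(E).
\end{equation}

\subsection{Growth of sumsets}

We use the following classical inequality.

\begin{thm}[\cite{Mac53,Kne56}]\label{t:kneser}
If $S,S'$ are nonempty compact subsets of the circle $\R/D\Z$, then $|S+S'|\ge\min(|S|+|S'|,D)$.
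\end{thm}

It implies that iterated sums of a set on the line grow in measure, even when all partial sums are confined to a fixed interval.

\begin{lemma}\label{l:growth}
Let $0<D\le2$, let $H\subset[0,D]$ be a compact set containing $0$ and $D$, and let $k\ge1$ be an integer. There is a Borel set $G\subset[0,2]$ with the following properties.
\begin{enumerate}[(i)]
\item Every element of $G$ is a sum of at most $3k$ elements of $H\cup\{-D\}$, with all partial sums in $[0,4]$.
\item $|G|\ge\min(k|H|,2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G_0\subset[0,D)$ be the set of residues modulo $D$ of sums of $k$ elements of $H$. By Theorem~\ref{t:kneser}, $|G_0|\ge\min(k|H|,D)$. To reach a point of $G_0$, add the $k$ summands one by one and subtract $D$ whenever the running total is at least $D$. This takes at most $2k$ steps, and the partial sums stay in $[0,2D)$.

If $k|H|<D$, take $G=G_0$. Otherwise the image of $G_0$ in the circle is compact and has full measure, so $G_0=[0,D)$. Adding $D$ at most $k$ more times, we reach every point of $G=[0,kD]\cap[0,2]$. Since $D\ge|H|$, property (ii) holds.
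\end{proof}

\section{From boxes to norms}\label{s:norms}

In this section we assume Theorem~\ref{t:box}. The choice of scales below is the standard normalization of an unconditional norm, due to Lozanovskii~\cite{Loz69}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
An unconditional norm is even and convex in each coordinate, so it is nondecreasing in each coordinate on $[0,\infty)^n$. Let $\tau$ maximize $\prod_j\tau_j$ over the points of $[0,\infty)^n$ with $\|\tau\|\le1$. All the $\tau_j$ are positive. If $v\in[0,\infty)^n$ and $\|v\|\le1$, then $(1-\eps)\tau+\eps v$ is a competitor for $0\le\eps\le1$. Differentiating the logarithm of the product at $\eps=0$ gives
\begin{equation}\label{e:loz}
\sum_{j=1}^n\frac{v_j}{\tau_j}\le n .
\end{equation}

Let $c=c(1)$ be the constant from Theorem~\ref{t:box}, and suppose $\overline\delta(A)>e^{-cn}$. Then $\Delta(A,A)$ contains a box with lowest corner $l$ and highest corner $u$, where $0\le l_j\le\tau_j$ and $\sum_ju_j/\tau_j>n$. Monotonicity gives $\|l\|\le1$, and \eqref{e:loz} gives $\|u\|>1$. So some point $v$ of the segment from $l$ to $u$ has $\|v\|=1$. There are $x,y\in A$ with $|x_j-y_j|=v_j$ for all $j$. Since the norm is unconditional, $\|x-y\|=1$. Thus $A$ is not $1$-avoiding.
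\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rank}]
Let $\Gamma\cong(\Z/2\Z)^r$ be the given group. Its elements are commuting involutions, so $X$ has a basis of common eigenvectors. The action is faithful, so the characters of these eigenvectors generate the dual group of $\Gamma$. Choose $r$ eigenvectors whose characters form a basis of the dual group. Then $\Gamma$ realizes all $2^r$ sign changes of these vectors, and the norm on their span $E$ is unconditional. Now apply \eqref{e:sub} and Theorem~\ref{t:main}.
\end{proof}

\section{Reflections on a line}\label{s:line}

Throughout this section $a,b\subset\R$ are periodic Borel sets with period $P$. Our goal is to bound $Q_1(a,b)$ by an average of indicators of events of the form
\[
(\text{a condition on }a)\ \text{ and }\ (\text{a condition on }b),
\]
each of which guarantees that certain distances occur between $a$ and $b$. We use two kinds of events.

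The first kind guarantees the single distance $|t|$. For $t\in\R$, let
\[
U_t(a,b)=\frac12\fint\Bigl[a(s)\max\bigl(b(s+t),b(s-t)\bigr)+b(s)\max\bigl(a(s+t),a(s-t)\bigr)\Bigr]ds .
\]

The second kind guarantees an interval of distances. Define the \textit{heavy set} of $a$ by
\[
g(a)=\{u\in\R: |a\cap[u,u+1]|>1/2\}.
\]
By the pigeonhole principle,
\begin{equation}\label{e:pigeon}
u\in g(a)\ \text{ and }\ u+t\in g(b)\quad\Longrightarrow\quad x+t\in b\ \text{ for some }x\in a .
\end{equation}
For $\ell>0$, let $g_\ell(b)$ be the set of $u$ for which $[u,u+\ell]\subset g(b)$ or $[u-\ell,u]\subset g(b)$, and put
\[
W_\ell(a,b)=\fint\ind_{g(a)}(u)\,\ind_{g_\ell(b)}(u)\,du .
\]
If $g(a)$ meets $g_\ell(b)$, then by \eqref{e:pigeon} every distance in $[0,\ell]$ occurs between $a$ and $b$.

\begin{prop}\label{p:line}
Let $M\ge2$ be an integer, and set
\[
\kappa=10^{-7},\qquad k=2^M,\qquad \mcL=\{2^M,2^{M+1},\dots,2^{2M-1}\},\qquad p=\sum_{\ell\in\mcL}\frac\kappa\ell .
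\]
The function $\omega=w-pw_0+144pk^{-2}w$ is nonnegative, and for all $a,b$,
\[
Q_1(a,b)\le\int\omega(t)\,U_t(a,b)\,dt+\sum_{\ell\in\mcL}\frac\kappa\ell\,W_\ell(a,b).
\]
\end{prop}

The total weight on the right is $1+144pk^{-2}$, which is barely more than $1$. Each length $\ell\in\mcL$ has weight $\kappa/\ell$, so the weighted sum of the lengths is $\kappa M$. We can make this as large as we like.

\subsection{The reflection defect}

We measure the failure of $b$ to be symmetric about $x$ by
\[
e_b(x)=\int_{-6}^6|b(x+t)-b(x-t)|\,dt .
\]
Define $e_a$ in the same way. The local and average \textit{defects} of the pair $(a,b)$ are
\[
d(u)=\int_u^{u+1}\bigl(a\,e_b+b\,e_a\bigr)(x)\,dx,\qquad \overline d=\fint d(u)\,du=\fint\bigl(a\,e_b+b\,e_a\bigr).
\]
We also write
\[
\alpha(u)=|a\cap[u,u+1]|,\qquad \alpha^+(u)=|a\cap[u,u+3]|,
\]
and define $\beta(u)$ and $\beta^+(u)$ likewise for $b$.

The composition of two reflections is a translation. So if $b$ is nearly symmetric about many points of $a$, then $b$ has many almost-periods. As is common in additive combinatorics, we then add these almost-periods together.

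\begin{lemma}\label{l:reflect}
Let $k\ge4$ be an integer and let $u\in\R$. Suppose $\alpha(u),\beta(u)>0$ and
\[
d(u)\le\frac{\alpha(u)\beta(u)}{200k}.
\]
\begin{enumerate}[(i)]
\item If $\alpha(u)\ge2/k$, then $[u-1,u+1]\subset g(b)$.
\item If $\alpha(u)<2/k$, then $\alpha(u)\le2\beta^+(u)/k$.
\end{enumerate}
The same statements hold with the roles of $a$ and $b$ exchanged.
\end{lemma}
\begin{proof}
Write $J=[u,u+1]$, $\alpha=\alpha(u)$, $\beta=\beta(u)$ and $\eps=1/(200k)$. We have $\int_{a\cap J}e_b\le\eps\alpha\beta$. By Markov's inequality and inner regularity, there is a compact set $F\subset a\cap J$ with $|F|\ge\alpha/2$ on which $e_b\le3\eps\beta$.

Let $V=[u-4,u+5]$. Take $x,x'\in F$ and put $h=2(x'-x)$. Reflecting $y$ in $x$ gives $2x-y$, and reflecting this point in $x'$ gives $y+h$. For $y\in V$ we have $|y-x|\le5$ and $|(2x-y)-x'|\le6$. Therefore
\begin{equation}\label{e:period}
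\int_V|b(y+h)-b(y)|\,dy\le e_b(x)+e_b(x')\le6\eps\beta .
\end{equation}

Let $H=2(F-\min F)$ and $D=\max H$. Then $|H|\ge\alpha$ and $0<D\le2$, and \eqref{e:period} holds for every $h\in H\cup(-H)$. Let $G$ be the set given by Lemma~\ref{l:growth}. Every $h\in G\cup(-G)$ is a sum of at most $3k$ elements of $H\cup(-H)$ whose partial sums $s$ lie in $[-4,4]$. For such $s$ we have $J+s\subset V$. Telescoping and using \eqref{e:period}, we get
\[
\int_J|b(y+h)-b(y)|\,dy\le18k\eps\beta\le\frac\beta{10}.
\]
In particular,
\begin{equation}\label{e:most}
|\{y\in b\cap J: y+h\notin b\}|\le\frac\beta{10}\qquad\text{for all }h\in G\cup(-G).
\end{equation}

Suppose first that $\alpha\ge2/k$. Then $G$ has full measure in $[0,2]$. Integrating \eqref{e:most} over $h\in[-2,2]$ gives
\[
\int_{b\cap J}\bigl|[y-2,y+2]\setminus b\bigr|\,dy\le\frac{4\beta}{10}.
\]
For $y\in J$, the interval $[y-2,y+2]$ contains $[u-1,u+2]$. Hence $|[u-1,u+2]\setminus b|\le4/10$, which proves (i).

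Now suppose that $\alpha<2/k$. Then $|G|\ge k\alpha$. By \eqref{e:most} and Fubini's theorem,
\[
\frac{9\beta}{10}\,k\alpha\le\int_G\int_{b\cap J}b(y+h)\,dy\,dh\le\int_{b\cap J}|b\cap[y,y+2]|\,dy\le\beta\,\beta^+(u).
\]
This proves (ii).
\end{proof}

Let $g=g(a)\cap g(b)$. The next lemma says that close pairs outside $g$ are paid for by the defect, up to a small error.

\begin{lemma}\label{l:light}
For every integer $k\ge4$,
\[
\fint\alpha\beta\le200k\,\overline d+144k^{-2}Q_1(a,b)+\fint\ind_g .
\]
\end{lemma}
\begin{proof}
We claim that for every $u$,
\begin{equation}\label{e:pointwise}
\alpha(u)\beta(u)\le200k\,d(u)+4k^{-2}\alpha^+(u)\beta^+(u)+\ind_g(u).
\end{equation}
We may assume that $\alpha(u)\beta(u)>200k\,d(u)$, so that Lemma~\ref{l:reflect} applies. If $\alpha(u)\ge2/k$, then $u\in g(b)$ by (i). Hence $\beta(u)>1/2\ge2/k$, and (i) with the roles exchanged gives $u\in g(a)$. So $u\in g$, and \eqref{e:pointwise} holds because $\alpha(u)\beta(u)\le1$. The case $\beta(u)\ge2/k$ is symmetric. If both numbers are less than $2/k$, multiply the two inequalities given by (ii). This proves the claim.

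Now average \eqref{e:pointwise} over $u$. Since $(3-|t|)_+\le36w(t)$, we have
\[
\fint\alpha^+\beta^+=\fint\!\int a(x)b(x+t)(3-|t|)_+\,dt\,dx\le36\,Q_1(a,b).\qedhere
\]
\end{proof}

\subsection{Heavy runs are long}

A run of points of $g$ can only end where the defect is large. This gives the following estimate. It is important that its constant does not depend on $M$.

\begin{lemma}\label{l:runs}
With the notation of Proposition~\ref{p:line},
\[
p\fint\ind_g\le\sum_{\ell\in\mcL}\frac\kappa\ell\,W_\ell(a,b)+32000\,\kappa\,\overline d .
\]
\end{lemma}
\begin{proof}
Let $Z$ be the set of integers $i$ with $\int_i^{i+2}(a\,e_b+b\,e_a)>1/3200$. Its density $\zeta=\#(Z\cap[0,P))/P$ satisfies $\zeta\le6400\,\overline d$. Let $Y=\bigcup_{i\in Z}[i,i+1]$.

If $u\notin Y$, then $d(u)\le1/3200$. If also $u\in g$, then $\alpha(u),\beta(u)>1/2$, and Lemma~\ref{l:reflect}(i) with $k=4$ gives $[u-1,u+1]\subset g$. It follows that each component $I$ of $\R\setminus Y$ is either contained in $g$ or disjoint from it. If $I\subset g$ and $|I|>2\ell$, then every point of $I$ lies in $g(a)\cap g_\ell(b)$.

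If $Z$ is empty, this gives $\fint\ind_g\le W_\ell(a,b)$ for all $\ell$, and we are done. Otherwise there are at most $\zeta P$ components $I$ modulo $P$, all of them bounded, and
\[
\fint\ind_g-W_\ell(a,b)\le\zeta+\frac1P\sum_{I:\,|I|\le2\ell}|I| .
\]
Multiply by $\kappa/\ell$ and sum over $\ell\in\mcL$. The lengths $\ell$ are distinct powers of two, so for each $I$,
\[
|I|\sum_{\ell\in\mcL:\ \ell\ge|I|/2}\frac\kappa\ell\le4\kappa .
\]
Also $p\le\kappa$. The total is therefore at most $5\kappa\zeta\le32000\,\kappa\,\overline d$.
\end{proof}

We now combine these estimates.

\begin{proof}[Proof of Proposition~\ref{p:line}]
Write $Q=Q_1(a,b)$ and
\[
q(t)=\frac12\fint a(s)\bigl(b(s+t)+b(s-t)\bigr)\,ds .
\]
This expression is symmetric in $a$ and $b$, and
\[
Q=\int wq,\qquad \fint\alpha\beta=\int w_0q .
\]
The identity $\max(x,y)=\frac12(x+y)+\frac12|x-y|$ shows that
\begin{equation}\label{e:gain}
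U_t(a,b)\ge q(t)\quad\text{for all }t,\qquad\text{and}\qquad\int_{-6}^6\bigl(U_t(a,b)-q(t)\bigr)\,dt=\frac{\overline d}4 .
\end{equation}

On $[-6,6]$ we have $w\ge1/24$, and $p\le2\kappa/k\le1/48$. So $w-pw_0$ is nonnegative everywhere and is at least $1/48$ on $[-6,6]$. In particular $\omega\ge0$. By \eqref{e:gain},
\[
Q=\int(w-pw_0)q+p\fint\alpha\beta\ \le\ \int(w-pw_0)\,U_t\,dt-\frac{\overline d}{192}+p\fint\alpha\beta .
\]
By Lemmas~\ref{l:light} and~\ref{l:runs}, and because $200kp\le400\kappa$,
\[
p\fint\alpha\beta\le32400\,\kappa\,\overline d+144pk^{-2}Q+\sum_{\ell\in\mcL}\frac\kappa\ell\,W_\ell(a,b).
\]
Since $32400\,\kappa<1/192$, the terms involving $\overline d$ have a nonpositive sum. Finally, $Q\le\int w\,U_t\,dt$ by \eqref{e:gain}. Using this in the term $144pk^{-2}Q$ completes the proof.
\end{proof}

\section{Long boxes by induction on the dimension}\label{s:boxes}

Fix $M\ge2$ and keep the notation of Proposition~\ref{p:line}. Put
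\[
\Lambda=k^2,\qquad\lambda=k^{-2},\qquad\theta=\int\omega(t)\,dt+\sum_{\ell\in\mcL}\frac\kappa\ell\,e^{-\lambda\ell}.
\]
We have $\int\omega=1-p+144p\lambda$ and $144p\le1$. For $\ell\in\mcL$ we have $\lambda\ell\le1$, and so $1-e^{-\lambda\ell}\ge\lambda\ell/2$. Therefore
\begin{equation}\label{e:theta}
\theta=1+144p\lambda-\sum_{\ell\in\mcL}\frac\kappa\ell\bigl(1-e^{-\lambda\ell}\bigr)\ \le\ 1-\lambda\Bigl(\frac{\kappa M}2-1\Bigr).
\end{equation}

Call a box $\prod_j[l_j,u_j]$ \textit{admissible} if $0\le l_j\le u_j\le\Lambda$ and $l_j\le12$ for all $j$. For $A,B\subset\R^n$, let $L(A,B)$ be the supremum of $\sum_ju_j$ over the admissible boxes contained in $\Delta(A,B)$. If there is no such box, set $L(A,B)=-\infty$.

\begin{lemma}\label{l:tensor}
For all periodic Borel sets $A,B\subset\R^n$,
\[
Q_n(A,B)\le\theta^ne^{\lambda L(A,B)} .
\]
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=0$ the space is a single point. Both sides equal $1$ if $A$ and $B$ are nonempty, and both equal $0$ otherwise.

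Let $n\ge1$ and write $L=L(A,B)$. For $x\in\R^{n-1}$, denote the fibres by $A_x=\{s:(x,s)\in A\}$ and $B_x=\{s:(x,s)\in B\}$. Then
\begin{equation}\label{e:fibres}
Q_n(A,B)=\fint\!\int_{\R^{n-1}}Q_1(A_x,B_{x+z})\prod_{j<n}w(z_j)\,dz\,dx .
\end{equation}
Define periodic subsets of $\R^{n-1}$ by
\[
A^s=\{x:s\in A_x\},\qquad B^s=\{x:s\in B_x\},
\]
\[
\widetilde A^u=\{x:u\in g(A_x)\},\qquad \widetilde B^{u,\ell}=\{x:u\in g_\ell(B_x)\}.
\]
These sets are Borel, jointly in $x$ and the parameter $s$ or $u$. For the last two, note that $|B_x\cap[u,u+1]|$ is Borel in $x$ and continuous in $u$, and the same holds for $A$.

Apply Proposition~\ref{p:line} to each pair of fibres in \eqref{e:fibres} and exchange the order of integration. This gives
\begin{align}
Q_n(A,B)\le{}&\int\omega(t)\fint\frac12\Bigl[Q_{n-1}\bigl(A^s,B^{s+t}\cup B^{s-t}\bigr)+Q_{n-1}\bigl(A^{s+t}\cup A^{s-t},B^s\bigr)\Bigr]ds\,dt\notag\\
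&+\sum_{\ell\in\mcL}\frac\kappa\ell\fint Q_{n-1}\bigl(\widetilde A^u,\widetilde B^{u,\ell}\bigr)\,du .\label{e:step}
\end{align}

Let $(A',B')$ be one of the two pairs in the first line. Then
\[
\Delta(A',B')\times\{|t|\}\subset\Delta(A,B).
\]
Since $|t|\le12$ on the support of $\omega$, we get $L(A',B')\le L$.

Now let $(A',B')$ be a pair in the second line. For all $x\in A'$ and $y\in B'$, every distance in $[0,\ell]$ occurs between $A_x$ and $B_y$, by \eqref{e:pigeon}. Hence
\[
\Delta(A',B')\times[0,\ell]\subset\Delta(A,B).
\]
Since $\ell\le\Lambda$, we get $L(A',B')\le L-\ell$.

By the induction hypothesis, the right side of \eqref{e:step} is at most
\[
\theta^{n-1}e^{\lambda L}\Bigl(\int\omega+\sum_{\ell\in\mcL}\frac\kappa\ell\,e^{-\lambda\ell}\Bigr)=\theta^ne^{\lambda L}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:box}]
Take $M=\lceil2(12R+2)/\kappa\rceil$ and $c(R)=\lambda/2=2^{-2M-1}$. By \eqref{e:theta},
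\[
\theta\le e^{-(12R+1)\lambda}.
\]
Suppose $\overline\delta(A)>e^{-\lambda n/2}$. Apply Lemma~\ref{l:approx} with $T=\frac1{12}\operatorname{diag}(\tau_1,\dots,\tau_n)$ and $\Lambda=k^2$. We obtain a periodic Borel set $B$ with $\delta(B)>e^{-\lambda n/2}$. By \eqref{e:lower} and Lemma~\ref{l:tensor},
\[
e^{-\lambda n}<Q_n(B,B)\le e^{-(12R+1)\lambda n+\lambda L(B,B)} .
\]
Thus $L(B,B)>12Rn$, and $\Delta(B,B)$ contains an admissible box with $\sum_ju_j>12Rn$. All coordinates of this box are at most $\Lambda$, so its image under $T$ is contained in $\Delta(A,A)$. That image has the required properties.
\end{proof}

For $R=1$ we have $M=2.8\cdot10^8$, which gives the value of $c$ quoted in the introduction.

\section{More structural observations}\label{s:more}

Two examples show that the form of Theorem~\ref{t:box} cannot be changed much. In both we take $\tau_j=1$.

First, the density threshold has to be exponential. The set $A=[0,1)^n+2\Z^n$ has density $2^{-n}$, and no point of $\Delta(A,A)$ has a coordinate equal to $1$. So $c(1)\le\log2$.

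Second, the absolute values are needed. Let $A$ be the set of $x$ with $x_1+\dots+x_n\in[0,\eta/2)+\eta\Z$. It has density $1/2$, and $A-A$ misses every hyperplane $z_1+\dots+z_n\in\eta/2+\eta\Z$. So the side lengths of any box inside $A-A$ add up to at most $\eta$.

Unconditionality enters our proof only because we forget whether an offset was $t$ or $-t$. For a general norm, the two offsets lead to different forbidden surfaces in the remaining coordinates, and the union of the two slices avoids neither of them. We leave the general case open.

\begin{qn}
Is there an absolute constant $c>0$ such that $m_1(X)\le e^{-cn}$ for every $n$-dimensional normed space $X$?
\end{qn}

Within the unconditional class, it remains to find the right base.

\begin{qn}
Does every $n$-dimensional unconditional space satisfy $m_1(X)\le2^{-n}$?
\end{qn}

A uniform bound of the form $2^{-n+o(n)}$ would be enough. Indeed, if $A$ is periodic and $1$-avoiding in $X$, then $A^m$ is $1$-avoiding in the $\ell_\infty$-sum of $m$ copies of $X$. That space is again unconditional, and we can take $m$-th roots. A positive answer would include the Euclidean norm in every dimension.

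As some evidence for the base $2$, we note that block structure is not needed in the Brunn--Minkowski argument of~\cite{KMOR16} when all the pieces have the same shape. Let $S\subset\R^n$ be a compact connected set of positive measure, and suppose that $A=\bigcup_i(x_i+S)$ is $1$-avoiding in some norm. By connectedness, the distances between two pieces $x_i+S$ and $x_j+S$ are either all less than $1$ or all greater than $1$. In the first case we call the pieces \textit{near}. Every piece is near to itself.

\begin{obs}
If no two pieces are near to exactly the same collection of pieces, then $\overline\delta(A)\le2^{-n}$.
\end{obs}
\begin{proof}
Let $i\ne j$. After exchanging $i$ and $j$ if necessary, some piece $x_m+S$ is near to $x_i+S$ and not near to $x_j+S$. Suppose that $x_i+s_1+s_2=x_j+s_3+s_4$ with $s_1,\dots,s_4\in S$. Then
\[
(x_i+s_1)-(x_m+s_4)=(x_j+s_3)-(x_m+s_2).
\]
The left side has norm less than $1$ and the right side has norm greater than $1$, a contradiction. So the sets $x_i+S+S$ are pairwise disjoint. By the Brunn--Minkowski inequality, $|S+S|\ge2^n|S|$.
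\end{proof}

It would be interesting to extend this argument to pieces of different shapes and sizes. That would give the bound $2^{-n}$ for every norm, without first answering the question of Cohen and Mani about block structure.

\begin{thebibliography}{ACMVZ24}

\bibitem[ABD26]{ABD26} N.~Alon, M.~Buci\'c and J.~Davies. Hadwiger--Nelson problem for typical norms. arXiv:2609.36220, 2026.

\bibitem[ACMVZ24]{ACMVZ24} G.~Ambrus, A.~Csisz\'arik, M.~Matolcsi, D.~Varga and P.~Zs\'amboki. The density of planar sets avoiding unit distances. \textit{Math. Program.} 207 (2024), 303--327.

\bibitem[BBMP19]{BBMP19} C.~Bachoc, T.~Bellitto, P.~Moustrou and A.~P\^echer. On the density of sets avoiding parallelohedron distance 1. \textit{Discrete Comput. Geom.} 62 (2019). arXiv:1708.00291.

\bibitem[BPT15]{BPT15} C.~Bachoc, A.~Passuello and A.~Thiery. The density of sets avoiding distance 1 in Euclidean space. \textit{Discrete Comput. Geom.} 53 (2015), 783--808.

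\bibitem[Bou86]{Bou86} J.~Bourgain. A Szemer\'edi type theorem for sets of positive density in $\R^k$. \textit{Israel J. Math.} 54 (1986), 307--316.

\bibitem[Buk08]{Buk08} B.~Bukh. Measurable sets with excluded distances. \textit{Geom. Funct. Anal.} 18 (2008), 668--697.

\bibitem[CM24]{CM24} A.~Cohen and N.~Mani. Clustering in typical unit-distance avoiding sets. arXiv:2407.05071, 2024.

\bibitem[Cro67]{Cro67} H.~T. Croft. Incidence incidents. \textit{Eureka} 30 (1967), 22--26.

\bibitem[Dav26a]{Dav26a} J.~Davies. Measurable obstructions for unmeasurable colourings. arXiv:2610.12301, 2026.

\bibitem[Dav26b]{Dav26b} J.~Davies. Colouring Euclidean spaces. arXiv:2612.00608, 2026.

\bibitem[FR87]{FR87} P.~Frankl and V.~R\"odl. Forbidden intersections. \textit{Trans. Amer. Math. Soc.} 300 (1987), 259--286.

\bibitem[FW81]{FW81} P.~Frankl and R.~M. Wilson. Intersection theorems with geometric consequences. \textit{Combinatorica} 1 (1981), 357--368.

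\bibitem[Hof26]{Hof26} I.~Hoffman. An upper bound of $(3\sqrt3/2+o(1))^d$ for the chromatic number of Euclidean space. Zenodo preprint, 2026.

\bibitem[KMOR16]{KMOR16} T.~Keleti, M.~Matolcsi, F.~M. de Oliveira Filho and I.~Z. Ruzsa. Better bounds for planar sets avoiding unit distances. \textit{Discrete Comput. Geom.} 55 (2016), 642--661.

\bibitem[Kne56]{Kne56} M.~Kneser. Summenmengen in lokalkompakten abelschen Gruppen. \textit{Math. Z.} 66 (1956), 88--110.

\bibitem[Loz69]{Loz69} G.~Ya. Lozanovskii. On some Banach lattices. \textit{Siberian Math. J.} 10 (1969), 419--431.

\bibitem[Mac53]{Mac53} A.~M. Macbeath. On measure of sum sets. II. The sum-theorem for the torus. \textit{Proc. Cambridge Philos. Soc.} 49 (1953), 40--43.

\bibitem[OV10]{OV10} F.~M. de Oliveira Filho and F.~Vallentin. Fourier analysis, linear programming, and densities of distance avoiding sets in $\R^n$. \textit{J. Eur. Math. Soc.} 12 (2010), 1417--1428.

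\end{thebibliography}

\end{document}
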